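# The $\mathsf e$-operator and the slice–ribbon conjecture for even pretzel knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sano's $\mathsf e$-operator on Khovanov homology separates the Conway knot from the Kinoshita–Terasaka knot and is natural under concordance. We analyze it by hand on two infinite classes of mutants of ribbon knots. For pretzel knots with an even parameter, it decides exactly which orderings of the parameters are slice. With earlier results on the unordered parameters, this proves the slice–ribbon conjecture for all such knots with no parameter $\pm1$, for any number of strands. We also show that the generalized Conway knots $C_{r,n}$ with $r\ge3$, $n\neq0$ have infinite concordance order, which completes the proof of a conjecture of Golla and Pinzón-Caicedo.

## 1. Introduction

Reduced Khovanov homology over a field takes the same value on mutant knots [KWZ26], so additional structure is needed to separate them. Following the $y$-ification of HOMFLY–PT homology [GH22, GHM24], Sano constructed an operator $\mathsf e$ of bidegree $(-2,4)$ on Khovanov homology. He found that it distinguishes four mutant pairs with 11 crossings, among them the Conway and Kinoshita–Terasaka knots [San26a, Theorem 5 and Section 6].

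Sano then proved that $\mathsf e$ commutes with concordance maps, and used this to show that 29 knots of previously unknown status are not slice [San26b]. Grlj combined $\mathsf e$ with $\mathrm{Sq}^2$ to treat the Conway knot and 40 others [Grl26]. These results are computer calculations on individual knots. Here we evaluate the obstruction on whole families.

We work in the smooth category. Let $H(K)$ be the equivariant Khovanov homology for the Frobenius algebra $\mathbb Q[t][X]/(X^2-t)$, where $X$ has quantum degree $2$. It is a bigraded $\mathbb Q[X,\mathsf e]$-module of rank one over $\mathbb Q[X]$ [Lee05]. An *invariant generator* is a class $z\in H^{0,-1}(K)$ that is not $X$-torsion and satisfies $\mathsf ez=0$. We use the following result.

**Sano's theorem** ([San26b, Theorem 2], equivariant version). *If $K$ is slice, then $H(K)$ has a graded $\mathbb Q[X,\mathsf e]$-summand $H(\text{unknot})=q^{-1}\mathbb Q[X]$ on which $\mathsf e=0$. In particular, $K$ has an invariant generator.*

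### Pretzel knots

By an *even pretzel knot* we mean $P(p_1,\dots,p_\ell)$ with $\ell\ge3$, all $|p_i|\ge2$, and exactly one $p_i$ even.

- It is *cancellable* if repeatedly deleting cyclically adjacent pairs $p,-p$ leaves either one parameter or two parameters with sum $\pm1$. Such a knot is ribbon [Lec15, Proposition 2.1].
- It is *paired* if some reordering is cancellable. Reorderings are compositions of mutations.

After the work of Greene and Jabuka on three odd strands [GJ11], Lecuona proved that a slice even pretzel knot is either paired or *exceptional* [Lec15, Theorem 1.1]. Exceptional knots have, up to order and overall sign, parameters
$$c,\ -c-2,\ -(c+1)^2/2,\ q_1,-q_1,\dots,q_m,-q_m\qquad(c\ge3\text{ odd}).$$
They are not algebraically slice, by a recent theorem of Saurabh [Sau26] that follows partial results in [Lec15, KLS22].

This leaves the order of the parameters, which the double branched cover does not see. Lecuona conjectured that only the cancellable orders are ribbon. Miller obstructed many four-strand cases with twisted Alexander polynomials [Mil17], and the analogous question for four-strand two-component links was answered in [AKPR21]. We treat every order and every number of strands.

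**Theorem 1.** *Let $K$ be a paired even pretzel knot that is not cancellable. After possibly mirroring $K$, none of the knots $K$, $K\#K$, $K\#K\#K,\dots$ has an invariant generator. Hence $K$ has infinite concordance order.*

**Theorem 2.** *An even pretzel knot is slice if and only if it is ribbon, if and only if it is cancellable.*

Theorem 2 follows from Theorem 1 and the results just quoted. The preprint [Sau26] is used only to remove the exceptional knots.

### Generalized Conway knots

For $r\ge2$, write $\{r,r+1\}=\{p,p'\}$ with $p$ even. In the diagram of $P(p,-p',-p,p')$, bring together the two top arcs lying to the left of the first and third twist regions. View them as a tangle of two horizontal arcs, and replace it by $2n$ vertical half-twists. The result is the generalized Conway knot $C_{r,n}$. Starting instead from $P(p,-p',p',-p)$ gives its ribbon mutant, the Kinoshita–Terasaka knot $KT_{r,n}$.

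The Conway knot $C_{2,1}$ is not slice [Pic20] and has infinite order [DKLT26]. Golla and Pinzón-Caicedo proved that $C_{2,n}$ has infinite order for $n\ne0$, and conjectured the same for general $r$ [GP26, Theorem 1.3, Conjecture 1.4]. Sano's calculations show that $C_{3,1},C_{3,2},C_{3,3},C_{4,1}$ are not slice [San26b].

**Theorem 3.** *The conclusions of Theorem 1 hold for $C_{r,n}$ whenever $r\ge3$ and $n\ne0$. Together with [GP26], it follows that $C_{r,n}$ has infinite order for all $r\ge2$ and $n\neq0$.*

Thus every knot in Theorems 1 and 3, suitably mirrored, has the same reduced Khovanov homology as a ribbon mutant but a different $\mathbb Q[X,\mathsf e]$-module $H$.

### Future directions

We do not settle the slice–ribbon conjecture for all pretzel knots. Parameters $\pm1$ are excluded, as they are in Lecuona's theorem. When all parameters are odd, every twist region has antiparallel strands, and the terms of $\mathsf e$ that drive our argument vanish. Our method also says nothing about topological sliceness.

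### Organization

Section 2 gives a criterion for an invariant tensor of $\mathfrak{sl}_2$ to contain only certain matchings. Section 3 turns an invariant generator into a solution of an explicit linear system. Theorem 1 is proved in Section 4 and Theorem 3 in Section 5.

## 2. Invariant tensors and noncrossing matchings

Let $e,f$ be the raising and lowering operators of $\mathfrak{sl}_2$. All representations are finite dimensional over $\mathbb Q$. The following is immediate from the decomposition into irreducibles.

**Lemma 2.1.** *A nonzero weight vector killed by $e^k$ has weight at least $1-k$. If equality holds, it is killed by $f$.*

Let $U$ be the two-dimensional irreducible representation, with highest and lowest weight vectors $v_+,v_-$. Let $\kappa$ act on these by opposite signs, so that $\kappa f=-f\kappa$.

A *cup diagram* is a noncrossing partial matching of points on a line with no unmatched point under an arc. It defines a tensor, with the invariant of $U\otimes U$ on each arc and $v_-$ at each unmatched point. Classically, the diagrams with $r$ unmatched points give a basis of the weight $-r$ part of $\ker f$ (see [FK97]). For $r=0$ this is a basis of the invariants, and up to signs it depends only on the cyclic order of the points.

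**Proposition 2.2.** *Let $y=v_+\otimes y'+v_-\otimes y''$ be an invariant in $U^{\otimes N}$, with factors numbered from $0$. Suppose that*
$$y'=\sum_{i\in J}\kappa_1\cdots\kappa_{i-1}\,\iota_i(y_i),$$
*where $y_i$ is an invariant on the factors other than $0,i$, and $\iota_i$ inserts $v_-$ at position $i$. Then every noncrossing matching in the expansion of $y$ joins $0$ to a point of $J$.*

*Proof.* Write $f_{<i}$ and $f_{>i}$ for the action of $f$ on the factors $1,\dots,i-1$ and on those after $i$. Their sum kills $y_i$, so
$$f^ry'=\sum_i\kappa_1\cdots\kappa_{i-1}\,\iota_i\big((-2f_{<i})^ry_i\big).$$
Assume $y\neq0$, and let $r$ be maximal such that some $f_{<i}^ry_i$ is nonzero.

Each $y_i$ is a sum of invariants pairing an irreducible on the left of $i$ with an isomorphic one on the right, of highest weight at most $r$. So $f_{<i}^ry_i$ is a sum of products of two lowest weight vectors of weight $-r$. The $i$-th term above is therefore a combination of cup diagrams with $2r+1$ unmatched points, of which $i$ is the middle one. Different terms cannot cancel, and $f^ry'\ne0$. Since $fy=0$ implies $fy'=0$, we get $r=0$.

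Hence $y_i$ is a combination of noncrossing matchings with no arc over $i$, and $\kappa_1\cdots\kappa_{i-1}$ acts on it by a sign. An invariant $y$ is determined by $y'$. So $y$ is a linear combination of the $y_i$, each with the arc $\{0,i\}$ added. ∎

## 3. The $\mathsf e$-operator on twist regions

### 3.1 Preliminaries

We use dotted cobordisms [BN05] with the conventions of [San26a] and $h=0$. The differential is written $\partial$. Let $\chi_c$ be the reverse saddle at a crossing $c$. These maps anticommute, square to zero and commute with dots. The commutator $[\partial,\chi_c]$ is the sum of the dots before and after $c$ on one strand.

List the crossings as $c_1,c_2,\dots$ in the order met along the knot. Each occurs twice, with indices of opposite parity, and
$$\mathsf e=\sum_{\mu<\nu}(-1)^{\mu+\nu}\chi_{c_\mu}\chi_{c_\nu}\tag{3.1}$$
([San26a, Section 3]; see also [Grl26, (2.1)]). The complex of $K\#K'$ is the tensor product over $\mathbb Q[X]$ of the two complexes, shifted by $q$. By (3.1), $\mathsf e$ acts on it as $\mathsf e\otimes1+1\otimes\mathsf e$.

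### 3.2 Twist tangles

Let $\mathsf E_0$ and $\mathsf E_1$ be the tangles with two vertical and two horizontal arcs. On $\mathsf E_1$ put
$$a=X_{\rm top}+X_{\rm bottom},\qquad b=X_{\rm top}-X_{\rm bottom}.$$
We count a vertical twist as positive if its $0$-resolution is $\mathsf E_0$. The complex of $p>0$ half-twists deformation retracts onto
$$C_p:\quad \mathsf E_0\xrightarrow{\ \text{saddle}\ }\mathsf E_1\xrightarrow{\ b\ }\mathsf E_1\xrightarrow{\ a\ }\mathsf E_1\xrightarrow{\ b\ }\cdots,$$
with $p$ copies of $\mathsf E_1$. The complex $C_{-p}$ has the arrows reversed ([Kho00], [San26a, Section 5.2]).

Label the copies $v_0,\dots,v_{|p|-1}$, starting next to $\mathsf E_0$, and call $d$ the *depth* of $v_d$. The arrow $\delta_d$ between $v_d$ and $v_{d+1}$ is $b$ for even $d$ and $a$ for odd $d$. On the span of the $v_d$ we write the differential as $aA+bB$.

Number the crossings downwards and put
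$$\xi=\sum_\mu(-1)^{\mu-1}\chi_\mu,\qquad u=\sum_{\mu<\nu}(-1)^{\mu+\nu}\chi_\mu\chi_\nu.$$
Let $X',X''$ be the dots at the top and bottom of one strand. Dots next to a crossing agree after composing with its saddle, so telescoping gives
$$[\partial,\xi]=X'-(-1)^pX'',\qquad[\partial,u]=(X'+(-1)^pX'')\,\xi.\tag{3.2}$$
Transfer $\xi$ and $u$ to $C_p$ by composing with the inclusion and the retraction. Boundary dots are central, so (3.2) persists. The next lemma is essentially in [San26a, Section 5.2]. We derive it to fix the signs.

**Lemma 3.1.** *Let $n_d=\lfloor(|p|-1-d)/2\rfloor$. Let $c_d=1$ if $d\equiv p\pmod 2$, and $c_d=0$ otherwise. The components of $\xi$ and $u$ between copies of $\mathsf E_1$ are*
$$\xi v_{d+1}=c_dv_d,\quad uv_{d+2}=n_dv_d\qquad(p>0),$$
$$\xi v_d=c_dv_{d+1},\quad uv_d=-n_dv_{d+2}\qquad(p<0).$$
*In particular these matrices commute, and $\xi^2=0$.*

*Proof.* For degree reasons the components are scalars. Name them $c_d,n_d$ as in the displays, with $c_{|p|-1}=n_{|p|-2}=0$. For $d\ge1$, the first relation in (3.2) says that $c_d\delta_d+c_{d-1}\delta_{d-1}$ equals $a$ for odd $p$ and $b$ for even $p$. This determines the $c_d$. The second relation gives $n_{d-1}-n_d=c_d$ for $1\le d\le|p|-2$, which determines the $n_d$. ∎

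### 3.3 Three types of diagrams

Put $\varepsilon_i=\operatorname{sgn}p_i$. After mirroring and cyclically permuting, each knot in Theorems 1 and 3 has one of the following forms, always with $\sum\varepsilon_i=0$.

- **(I)** $P(p_1,\dots,p_N)$, with $p_1$ even and $\sum p_i=-1$.
- **(II)** $P(k,p_1,\dots,p_N)$, with $k>0$ even and $\sum p_i=0$.
- **(III)** $C_{r,n}$, with $k=2n>0$, $N=4$ and $(p_1,\dots,p_4)=(p,-p',-p,p')$.

We call regions $1,\dots,N$ the *sites*, and give the region with $k$ crossings the number $0$. The two strands at a site are parallel, and run alternately up and down from site to site. The strands of region $0$ are antiparallel. The knot passes through the regions in the order
$$\text{(I) }\ 1,2,\dots,N,1,N,\dots,2;\qquad\text{(II) }\ 0,1,\dots,N,0,N,\dots,1;$$
$$\text{(III) }\ 1,4,3,4,0,3,2,1,2,0.$$

In (3.1), a downward passage through a region contributes $u$ and an upward one contributes $-u$. The two passages carry opposite multiples of $\xi$. So two regions contribute $\pm2\xi_i\xi_j$ if they interlace, and $0$ otherwise. Up to an irrelevant overall sign, $\mathsf e$ is therefore $2\bar e$ plus terms containing $\xi_0$, where
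$$\bar e=\begin{cases}e+\xi_1\sum_{i>1}\pm\xi_i&\text{(I)}\\ e&\text{(II)}\\ e\pm\xi_1\xi_2\pm\xi_3\xi_4&\text{(III)}\end{cases}\qquad e=\sum_{i=1}^Ne_i,\quad e_i=(-1)^iu_i.\tag{3.3}$$

Let $C$ be the complex obtained by retracting every region. Each term of $\mathsf e$ involves at most one operator from each region, so the same formula holds on $C$ with the transferred operators.

Let $L$ be the pretzel closure of $C_{p_1}\otimes\dots\otimes C_{p_N}$, where $\otimes$ is horizontal juxtaposition. Let $a_i$ be the sum of the two dots to the left of site $i$. Their difference $b$ does not depend on $i$, and it kills every term containing $\mathsf E_0$. The remaining terms form $R\otimes V$, where
$$R=\mathbb Q[a,b]/(ab),\qquad 4t=a^2+b^2,\qquad V=\bigotimes_iV_i,\qquad V_i=\langle v_0,\dots,v_{|p_i|-1}\rangle.$$
We use Koszul signs with $v_d$ of parity $d$; shifting a factor changes the tensor product only by an isomorphism. We place the base point so that $X=(a_1-b)/2$.

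In type (I), $C=L$. In the other types,
$$C=(L_0\to L\to\dots\to L),$$
with $k$ copies of $L$. The last arrow is $b$ in type (II) and $\pm(a_1-a_3)/2$ in type (III). In type (III), $L_0$ is the complex of the unknot $P(p,-p')\#P(-p,p')$, so its homology lies in degree $-k$.

At site $i$, the object $v_d$ is shifted by $(\varepsilon_i(d+1),\,-p_i-\varepsilon_i(2d+1))$. The last object of region $0$ is shifted by $(0,1)$, and $1\in R$ has quantum degree $-2$. Hence, in the last copy of $L$,
$$v_{d_1}\otimes\dots\otimes v_{d_N}\ \text{ has bidegree }(g,\,-1-2g),\qquad g=\sum\varepsilon_id_i.\tag{3.4}$$
We call $g$ the *degree* and $S=\{i:d_i>0\}$ the *support* of this basis vector. Put $\varepsilon(S)=\sum_{i\in S}\varepsilon_i$.

Define $\rho:C\to V$ by projecting to the last copy of $L$, discarding the terms containing $\mathsf E_0$, and setting $a=b=0$. A $b$-linear map from a term containing $\mathsf E_0$ to $R$ lands in $\operatorname{ann}(b)=aR$. Also, $\xi_0$ never maps into the last copy. Hence
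$$\rho\,\partial=0,\qquad\rho\,\mathsf e=2\bar e\,\rho.\tag{3.5}$$
In types (I) and (III) we need not set $b=0$, and we then get a chain map $C\to(V[b],\,bB)$, where $B=\sum B_i$.

### 3.4 Reduction modulo $b$

Modulo $b$, each $C_{p_i}$ is a direct sum of pieces:

- the one-crossing complex on $\{\mathsf E_0,v_0\}$;
- the cones of $a$ on $\{v_{2l-1},v_{2l}\}$;
- the single object $v_{|p_i|-1}$, if $p_i$ is even.

Let $G_S$ be the closure, modulo $b$, of the one-crossing complexes at the sites outside $S$. We grade it so that its term $R/b$ is in degree $0$.

**Lemma 3.2.**

1. *If $\varepsilon(S)=0$, then $H(G_S)=\mathbb Q[a_1]$ lies in degree $0$ and is generated by a cycle with component $1$ in $R/b$. On it $a_i$ acts as $(-1)^{\#\{l<i\,:\,l\notin S\}}a_1$.*
2. *If $\varepsilon(S)=1$, then $G_S$ is acyclic.*
3. *If $\varepsilon(S)\ge1$, then $G_S$ maps to an acyclic complex of the same kind, by a chain map that commutes with the $a_i$ and is the identity on $R/b$.*

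*Proof.* Cancel opposite crossings by Reidemeister II equivalences, which are the identity up to sign on the terms without $\mathsf E_0$. In (1) this leaves $R/b=\mathbb Q[a]$, and a dot changes sign up to homotopy when it passes a crossing. In (2) it leaves the merge map $R/b\to\mathbb Q[X]$, which is an isomorphism. For (3), append $\varepsilon(S)-1$ positive crossings using the inclusion $\mathsf E_1\to(\mathsf E_0\to\mathsf E_1)$, and argue as in (2). ∎

In types (I) and (II), put $C'=C$ and $M=L/bL$, using the last copy of $L$. In type (III), let $C'$ be the subcomplex formed by the copies of $L$, and put $M=C'/bC'$. In all types there is a surjective chain map $C'\to M$, and $C/C'$ has no homology in degrees $\ge-1$.

The complex $M$ splits according to the choice of a piece at each site. Each summand has the form $G_S\otimes W$ with differential $\partial_G+\partial_W$. Here $W$ is a graded vector space, and the entries of $\partial_W$ are linear in the $a_i$. By Lemma 3.2(2), the summands with $\varepsilon(S)=1$ are acyclic.

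Define $\lambda:C\to\mathbb Q[a]=q^{-1}\mathbb Q[X]$ by projecting to $G_\varnothing$ in the last copy of $L/bL$ and applying Reidemeister II retractions. In type (III) we cancel site $1$ with $2$ and site $3$ with $4$, so that $a_1-a_3$ is killed. Then $\lambda$ is a $\mathbb Q[X]$-linear chain map, and it preserves bidegrees by (3.4).

**Lemma 3.3.** *The map $\lambda$ is an isomorphism on homology after inverting $X$, and $\lambda\mathsf e$ is null-homotopic over $\mathbb Q[X]$. Consequently, if some $K\#\cdots\#K$ has an invariant generator, then so does $K$.*

*Proof.* After inverting $t$, the operator $b^2/4t$ is idempotent. So $G_\varnothing$ becomes a summand of the last copy of $L$, which is a subcomplex of $C$. Thus $\lambda$ is onto on localized homology, and both sides have rank one.

The cocycle $\lambda\mathsf e$ is supported in degree $2$, and its restriction to $C'$ factors through $M$. The operators $u_i,\xi_i$ cannot remove a negative site from the support. At a positive site with odd $p_i$ we have $\xi_iv_1=0$. By (3.3), $\lambda\mathsf e$ can therefore be nonzero only on summands with $S=\varnothing$, or with $S$ a single positive site.

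These summands and $C/C'$ are bounded complexes of free $\mathbb Q[X]$-modules with no homology in positive degrees. By the universal coefficient theorem, $\lambda\mathsf e$ is null-homotopic on $C'$, and then on $C$. For the last claim, apply $1\otimes\lambda\otimes\dots\otimes\lambda$ to the invariant generator. ∎

On basis vectors with support $S$, put
$$\widetilde A=\sum_i(-1)^{\#\{l<i\,:\,l\notin S\}}A_i.$$
Koszul signs are understood in addition to the displayed sign. Write $x_S$ for the part of $x\in V$ with support $S$.

**Proposition 3.4.** *If some $K\#\cdots\#K$ has an invariant generator, then there is $x\in V$ of degree $0$ such that:*

- **(a)** *the coefficient of $v_0\otimes\dots\otimes v_0$ is $1$;*
- **(b)** *$x_S=0$ if $\varepsilon(S)>0$;*
- **(c)** *$\widetilde Ax_S=0$ if $\varepsilon(S)=0$, provided in type (III) that $|S\cap\{1,2\}|$ is even;*
- **(d)** *$\bar ex=0$;*
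- **(e)** *$Bx=0$ in types (I) and (III).*

*Proof.* By Lemma 3.3, $K$ has an invariant generator. Represent it by a cycle $z\in C'$ and put $x=\rho(z)$. Then (d) follows from (3.5), and (e) from the chain map to $V[b]$. If $\varepsilon(S)>0$, Lemma 3.2(3) shows that $\rho$ factors on $G_S\otimes W$ through an acyclic complex. This gives (b).

Now let $\varepsilon(S)=0$, and decompose the image of $z$ in $G_S\otimes W$ as $\sum z^j$ by the degree in $G_S$. The highest term is a $\partial_G$-cycle. Since $H(G_S)$ lies in degree $0$, we may subtract boundaries until $z^j=0$ for $j>0$. Then
$$\partial_Gz^0=0,\qquad\partial_Wz^0=-\partial_Gz^{-1}.$$
So $[z^0]\in\mathbb Q[a_1]\otimes W$ is killed by $\partial_W$. Its component in the last copy, reduced modulo $a_1$, is the corresponding part of $x$.

By Lemma 3.2(1), $\partial_W$ acts on that copy as $a_1\widetilde A$. In type (III), the incoming arrow $\pm(a_1-a_3)/2$ acts as zero under the parity assumption. Cancelling $a_1$ gives (c).

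For $S=\varnothing$, the same description shows that the coefficient in (a) is $\pm\lambda(z)$. This is a nonzero scalar by Lemma 3.3 and the bidegree of $z$, and we rescale it to $1$. ∎

### 3.5 An $\mathfrak{sl}_2$-action on $V$

By Lemma 3.1, $e_i$ is a single Jordan block on the even depths in $V_i$, and another on the odd depths. So it extends uniquely to an $\mathfrak{sl}_2$-action for which the $v_d$ are weight vectors. Let $f_i$ be its lowering operator, and put $f=\sum f_i$.

Let $\hat p_i$ be whichever of $p_i,p_i+1$ is odd, and write $\hat p_i=\varepsilon_i(2m_i+1)$. Counting the lengths of the blocks gives
$$\operatorname{wt}(v_d)=\begin{cases}\varepsilon_i(m_i-d)-1&\text{if $p_i$ is even and }v_d\in\operatorname{im}\xi_i,\\ \varepsilon_i(m_i-d)&\text{otherwise.}\end{cases}\tag{3.6}$$

## 4. Pretzel knots

Let $K$ be paired, of type (I) or (II). The $\hat p_i$ then cancel in pairs, so $m_i\ge1$ and $\sum\varepsilon_im_i=0$.

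**Proposition 4.1.** *If a vector $x$ as in Proposition 3.4 exists, then the sites have a noncrossing perfect matching with $\hat p_i=-\hat p_j$ on each arc.*

Deleting innermost arcs, and in type (I) leaving the arc at site $1$ until the end, shows that $K$ is then cancellable. So Proposition 4.1 and Sano's theorem imply Theorem 1.

The quantity $\sum_{d_i\text{ odd}}\varepsilon_i$ is preserved by $\bar e$, lowered by one by $\widetilde A$, and raised by one by $B$. We may therefore replace $x$ by the part on which it is zero. Since $x$ has degree $0$, every basis vector occurring in $x$ now satisfies
$$\sum\varepsilon_i\lceil d_i/2\rceil=0.\tag{4.1}$$

### 4.1 Weights

Call a basis vector *shallow* if all $d_i\le2$.

**Lemma 4.2.**

1. *$fx=0$.*
2. *A basis vector occurring in $x$ with $d_i\le2$ at all positive sites is shallow and has $\varepsilon(S)=0$.*
3. *Its support satisfies $\sum_{i\in S}\varepsilon_im_i\ge0$.*

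*Proof.* (1) In type (I), write $x=x'+x''$, where $x''$ collects the basis vectors whose first factor is in $\operatorname{im}\xi_1$. In type (II), put $x'=x$ and $x''=0$. Condition (d) gives
$$ex'=0,\qquad ex''=-(\bar e-e)x'.$$
Since $e$ commutes with the $\xi_i$, we get $e^2x''=0$. By (3.6), $x'$ has weight $0$ and $x''$ has weight $-1$. Lemma 2.1 gives $fx=0$.

(2) By (4.1) and (b),
$$0=\sum\varepsilon_i\lceil d_i/2\rceil\le\varepsilon(S)\le0.$$
The first inequality is strict unless the vector is shallow.

(3) Every matrix entry of $\bar e$ either preserves the support or strictly lowers $\varepsilon(S)$. By (b), $x_S$ is killed by the support-preserving part of $\bar e$. That part again has the form (3.3), with $v_0$ deleted from $V_i$ for $i\in S$ and with the operators at the other sites set to zero.

Extend the shortened Jordan blocks to $\mathfrak{sl}_2$-actions. For $i\in S$, the vectors $v_1,v_2$ now have weight $\varepsilon_i(m_i-1)$, or one less in the first case of (3.6). So our basis vector has weight $\sum_S\varepsilon_im_i$, or one less when that case occurs. The argument for (1) shows that the corresponding part of $x_S$ is killed by the new raising operator, or by its square, respectively. Lemma 2.1 gives the inequality in both cases. ∎

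### 4.2 The shallow part

Assume for now that $p_1\ne2$, so that every $V_i$ contains $v_2$. Let $y$ be the shallow part of $x$. Give $\langle v_0,v_1,v_2\rangle\subset V_i$ a new $\mathfrak{sl}_2$-action $(e^\circ,f^\circ)$, where $f^\circ$ keeps only the entry of $f_i$ between $v_0$ and $v_2$. Then $v_1$ is invariant, $\langle v_0,v_2\rangle\cong U$, and $v_d$ has weight $\varepsilon_i(1-d)$.

The operator $f$ increases depth at positive sites. By Lemma 4.2(2), only $y$ contributes to the shallow part of $fx$, so $f^\circ y=0$. Since $y$ has weight zero, it is invariant.

Decompose $y=\sum y_\Phi$ according to the set $\Phi$ of sites carrying $v_1$. Each $y_\Phi$ is an invariant in a tensor power of $U$. For a positive site $i$ and a negative site $j$, we claim that
$$y_{\{i,j\}}\ne0\ \Longrightarrow\ m_i\ge m_j.\tag{4.2}$$
Indeed, the Weyl element fixes $y_{\{i,j\}}$ and exchanges the lines of $v_0$ and $v_2$. So two supports occur whose union is the set of all sites and whose intersection is $\{i,j\}$. Adding their inequalities from Lemma 4.2(3) gives (4.2).

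*Proof of Proposition 4.1 for $p_1\neq2$.* Condition (c) gives $\widetilde Ay=0$. Let $\kappa_l$ act at site $l$ by $-1$ on $v_2$ and by $1$ on $v_0,v_1$. On shallow vectors, the sign of $A_i$ in $\widetilde A$, including the Koszul sign, is $(-1)^{i-1}\prod_{l<i}\kappa_l$.

Fix a negative site $j$. Let $y'$ be the coefficient in $y_\varnothing$ of the highest weight vector $v_2$ at $j$. The part of $\widetilde Ay=0$ with $\Phi=\{j\}$ reads
$$\Big(\prod_{l<j}\kappa_l\Big)y'=\sum_{\varepsilon_i=1}\pm\Big(\prod_{l<i}\kappa_l\Big)\iota_i\big(y_{\{i,j\}}\big),\tag{4.3}$$
where $\iota_i$ inserts the lowest weight vector $v_2$ at $i$.

Multiply by $\prod_{l<j}\kappa_l$. The product of all the $\kappa_l$ acts by a sign on each weight space. So we obtain the hypothesis of Proposition 2.2 for the cyclic order starting at $j$. Together with (4.2), this gives:

$(*_j)$ *Every noncrossing matching in $y_\varnothing$ joins $j$ to a positive site $i$ with $m_i\ge m_j$.*

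By (a), some matching in $y_\varnothing$ has a nonzero coefficient on $v_0\otimes\dots\otimes v_0$. Each of its arcs must join sites of opposite sign. By $(*_j)$, we have $m_i\ge m_j$ on each arc. Since $\sum\varepsilon_im_i=0$, all these inequalities are equalities. ∎

### 4.3 The case $p_1=2$

Here $m_1=1$ and $V_1=\langle v_0,v_1\rangle$. Write the shallow part of $x$ as $v_0\otimes y^0+v_1\otimes y^1$. As before, $f^\circ$ kills $y^0$ and $y^1$, which have weights $-1$ and $0$. Adjoin a formal vector $v_2=f^\circ v_0$ at site $1$ and put
$$y=v_0\otimes y^0+v_1\otimes y^1-v_2\otimes e^\circ y^0.$$
This vector is invariant. We check that the preceding proof applies to it.

Condition (e) and Lemma 4.2(2) give $y^0=B^\circ y^1$, where $B^\circ$ keeps the entries of $\sum_{l>1}B_l$ between $v_0$ and $v_1$. Since $e^\circ y^1=0$,
$$e^\circ y^0=\Xi y^1,\qquad \Xi=[e^\circ,B^\circ].$$
At each site, this commutator is a multiple of $\xi_l$ acting between $v_1$ and $v_2$. In particular $\Xi$ preserves supports. The added term thus creates no new supports, and (4.2) still holds.

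Let $j$ be negative with $m_j\ge2$. Then $y_{\{1,j\}}=0$ by (4.2). Let $\widetilde A'$ be the operator $\widetilde A$ on the sites $l>1$. By (c), it kills $y^0$ and $y^1$. The vanishing of $\widetilde A'y^0$ is the part of (4.3) with $v_0$ at site $1$.

The part with $v_2$ at site $1$ requires the $\Phi=\{j\}$ component of
$$\widetilde A'\Xi y^1=(\widetilde A'\Xi+\Xi\widetilde A')\,y^1$$
to vanish. The operator in parentheses is diagonal, because terms at different sites anticommute and $A_l\xi_l+\xi_lA_l$ is diagonal. The component of $y^1$ in question is $y_{\{1,j\}}=0$.

So (4.3), and hence $(*_j)$, holds whenever $m_j\ge2$. When $m_j=1$, the inequality $m_i\ge m_j$ is automatic. The last paragraph of Section 4.2 now applies unchanged. This completes the proofs of Proposition 4.1 and Theorems 1 and 2. ∎

## 5. Generalized Conway knots

*Proof of Theorem 3.* The mirror of $C_{r,n}$ is $C_{r,-n}$, so we may assume type (III). Sites $1,4$ are positive and sites $2,3$ are negative. Since $r\ge3$, we have $p\ge4$.

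Suppose $x$ is as in Proposition 3.4. Write $x_{d_1d_2d_3d_4}$ for its coefficients, taken to be zero if a depth is out of range. By (a) and (b),
$$x_{0000}=1,\qquad x_{1302}=x_{1032}=x_{2301}=x_{2031}=0.$$
Conditions (e) and (c) give the following equations.

| Vector | Coefficient | Equation |
|---|---|---|
| $Bx$ | $0001$ | $1+x_{0101}+x_{0011}=0$ |
| $Bx$ | $1101$ | $x_{0101}+x_{1111}+x_{1100}=0$ |
| $Bx$ | $1202$ | $x_{0202}=x_{1212}$ |
| $Bx$ | $1022$ | $x_{0022}=x_{1122}$ |
| $Bx$ | $2021$ | $x_{2121}=-x_{2020}$ |
| $Bx$ | $2201$ | $x_{2211}=-x_{2200}$ |
| $\widetilde Ax$ | $2100$ | $x_{1100}=-x_{2200}$ |
| $\widetilde Ax$ | $0012$ | $x_{0022}=x_{0011}$ |
| $\widetilde Ax$ | $2111$ | $x_{1111}+x_{2211}=x_{2121}$ |
| $\widetilde Ax$ | $1112$ | $x_{1122}=x_{1212}+x_{1111}$ |

Put $\alpha=x_{1100}$ and $\beta=-x_{0011}$. Solving gives $x_{1111}=1-\alpha-\beta$ and
$$x_{2200}=-\alpha,\quad x_{0022}=x_{1122}=-\beta,\quad x_{0202}=\alpha-1,\quad x_{0101}=x_{2020}=-x_{2121}=\beta-1.\tag{5.1}$$

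Since $\mathsf e$ is a chain map, $\bar e$ commutes with $B$. Both operators are sums of a part on sites $1,2$ and a part on sites $3,4$. The two resulting commutators lower the degrees of different factors, so each vanishes. Thus
$$w=(B_1+B_2)x$$
is killed by $\bar e$.

Let $w'$ be the part of $w$ with $d_1$ odd and $d_3$ even. Neither $\xi_1$ nor $\xi_3$ has a component into this part, so $ew'=0$. The vector $w'$ has degree $1$, and $\sum\varepsilon_im_i=1$. Its weight is therefore zero by (3.6), and $fw'=0$.

The entries of $e_1,e_2,e_3,e_4$ have signs $-,-,+,+$. In a block of length $l+1$, the entry of $e_i$ between the two smallest depths has absolute value $l$. So the corresponding entries of $f_1,f_2,f_3,f_4$ are $-1,-1,1,1$. The coefficients $1002$ and $3101$ of $fw'=0$ now give
$$0=w_{1000}-w_{1202}+w_{1022}=(1-x_{1100})-x_{0202}+(x_{0022}-x_{1122})=2(1-\alpha),$$
$$0=-w_{1101}-w_{3301}+w_{3121}=-x_{0101}-x_{2301}+x_{2121}=2(1-\beta).$$
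Hence $\alpha=\beta=1$.

Finally, put $l=p/2-1$ and $l'=(p'-1)/2$. By (5.1), the coefficients $0020$ and $0200$ of $\bar ex=0$ give
$$0=l-l\,x_{2020}+l'x_{0022}=l-l',$$
$$0=-l'-l\,x_{2200}+l'x_{0202}\pm x_{1100}=l-l'\pm1.$$
These are incompatible. So no $K\#\cdots\#K$ has an invariant generator, and by Sano's theorem none is slice. ∎

*Remark 5.1.* For $r=2$, the vectors $v_2,v_3$ are missing at sites $1$ and $3$, and the argument does not apply. This agrees with Sano's calculation that $\mathsf e$ alone does not obstruct the Conway knot from being slice [San26b, Remark 6.13].
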